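\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\begin{document}

\title{A Voronoi approach to the problem of covering\\ the plane exactly once with identical disks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Arbitrary arrangements of identical disks in the plane are considered. It is proved that the fraction of the plane lying in exactly one disk is at most $\sqrt{48}-6=0.928\ldots$, a value attained by a hexagonal lattice. This confirms a conjecture of L.~Fejes T\'oth and answers a question of Edelsbrunner, Iglesias-Ham, and Kurlin. More generally, all possible pairs of uncovered and multiply covered fractions are determined. The optimal trade-off between them is given by hexagonal lattices throughout the range from packing to covering. In particular, every covering by identical disks covers a fraction at least $2\pi/\sqrt{27}-1$ of the plane more than once. No restriction is placed on the overlaps, and the proof does not rely on a computer.
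\end{abstract}

\section{Introduction}\label{sec:intro}

This work deals with the problem of placing identical disks so that as much of the plane as possible belongs to exactly one of them. Gaps and overlaps both count as losses, so one expects the best arrangement to be neither a packing nor a covering. The natural candidate is the hexagonal lattice in which each disk covers an arc of $30^\circ$ on each of six neighboring circles. It covers the fraction $\sqrt{48}-6$ of the plane exactly once. The conjecture that no arrangement does better goes back to L.~Fejes T\'oth~\cite{lagerungen}.

Hexagonal lattices are known to be optimal for several related problems. They give the densest packing~\cite{thue} and the thinnest covering~\cite{kershner}, and they cover the largest fraction of the plane among arrangements of a prescribed density~\cite{lagerungen}. These theorems do not settle the conjecture, because they charge for every disk. A point lying in $j$ disks adds $j-1$ to the excess density, whereas in the present problem it is lost only once. Thus disks may be piled up at no further cost, and their number per unit area is not bounded.

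The conjecture has been verified for special families of arrangements. Bal\'azs~\cite{balazs} considered lattices, and G.~Blind and R.~Blind~\cite{blind} considered, as far as we know, arrangements with restricted overlaps. (We have not had access to these two papers, and nothing below depends on them.) Motivated by a model of chromatin, Edelsbrunner, Iglesias-Ham, and Kurlin~\cite{eik} gave a computer-assisted proof for lattices. They asked whether the same arrangement is optimal among all configurations of congruent disks.

We answer this question affirmatively, and we solve the problem for every relative weight of gaps and overlaps. The result contains the three classical theorems mentioned above. At the covering end it says that the lower bound in Kershner's theorem remains true when all multiplicities greater than two are counted as two.

The proof starts by restricting each disk to its Voronoi cell. This is the partition used in~\cite{lagerungen} for density estimates and in~\cite[\S5]{birgin} for the exact evaluation of the uncovered area. The convexity argument that singles out equilateral triangles is also classical~\cite{lagerungen}. It does not apply to obtuse Delaunay triangles, nor to edges so short that the overlap of two disks is no longer a thin lens. Transferring area across the long sides of obtuse triangles is an idea of Moln\'ar~\cite{molnar}, and redistributing a truncated score among cells is familiar from Hales's work~\cite{hales}. The ingredient introduced here is a capped potential that is transported along the Voronoi edges. Its monotonicity takes care of both difficulties.

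The paper has the following structure. Section~\ref{sec:problem} defines the problem and states the results. Section~\ref{sec:reduction} reduces the main inequality to an inequality for a single triangle, which is established in Section~\ref{sec:triangles}. The proofs are completed in Section~\ref{sec:proofs}, and Section~\ref{sec:final} contains closing remarks.\\

\noindent
\textbf{Notation:} $B(x)$ is the open disk with center $x\in\R^2$ and radius one, and $\vol(S)$ is the area of~$S$. We write $t^+:=\max\{t,0\}$. Sets of zero area are ignored when areas are compared. Throughout,
\[
\eps:=\frac{2\pi}{\sqrt{27}}-1=0.2091\ldots<0.21 .
\]

\section{The simple covering problem}\label{sec:problem}

Let $X\subset\R^2$ be a set of centers and let $N(z)$ be the number of $x\in X$ with $z\in B(x)$. For a bounded measurable set $Q$, the uncovered and the multiply covered areas are
\[
U(Q):=\vol\{z\in Q \mid N(z)=0\},\qquad M(Q):=\vol\{z\in Q\mid N(z)\ge 2\}.
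\]
The area covered exactly once is $\vol(Q)-U(Q)-M(Q)$. Repeating a center leaves $U$ unchanged and cannot decrease $M$, so nothing is lost by taking $X$ to be a set. We call $X$ \emph{periodic} if it is a nonempty finite union of translates of a two-dimensional lattice. In that case, $u$ and $m$ denote the values of $U/\vol$ and $M/\vol$ on a fundamental domain.

For $\om\in[0,\pi/6]$, let $X_\om$ be the hexagonal lattice with minimal distance $2\cos\om$. Then $X_0$ gives the densest packing and $X_{\pi/6}$ gives the thinnest covering. In $X_\om$ no point lies in three disks, and two neighboring disks meet in a lens of area $2(\om-\sin\om\cos\om)$. Hence the fractions of $X_\om$ are
\begin{equation}\label{eq:hex}
m_\om=\frac{\sqrt3\,(\om-\sin\om\cos\om)}{\cos^2\om},\qquad
u_\om=1-\frac{\pi}{2\sqrt3\cos^2\om}+m_\om .
\end{equation}
In particular $m_0=0$, $u_{\pi/6}=0$, and $m_{\pi/6}=\eps$. For $\om\in(0,\pi/6)$ define
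\begin{equation}\label{eq:weights}
\lambda_\om:=\frac{\pi}{6\om}-1,\qquad \gamma_\om:=1-\frac{\pi\tan\om}{2\sqrt3\,\om}.
\end{equation}
The weight $\lambda_\om$ takes every value in $(0,\infty)$, and substitution in~\eqref{eq:hex} gives $u_\om+\lambda_\om m_\om=\gamma_\om$. Equal weights correspond to $\om=\pi/12$, for which $\lambda_\om=1$ and $1-\gamma_\om=\sqrt{48}-6$.

\begin{thm}\label{thm:periodic}
Let $\om\in(0,\pi/6)$. Every periodic set $X$ satisfies
\begin{equation}\label{eq:main}
u+\lambda_\om m\ge\gamma_\om ,
\end{equation}
with equality if and only if $X$ is congruent to $X_\om$.
\end{thm}

Periodicity is needed only for the statement about equality.

\begin{thm}\label{thm:general}
Let $X\subset\R^2$ be arbitrary, let $Q$ be a square of side $L$, and let $\om\in(0,\pi/6)$. Then
\begin{equation}\label{eq:finite}
U(Q)+\lambda_\om M(Q)\ge\gamma_\om(L+2)^2-\max\{1,\lambda_\om\}\,(4L+4).
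\end{equation}
In particular, the part of $Q$ covered exactly once has area at most $(\sqrt{48}-6)(L+2)^2$.
\end{thm}

Letting $L\to\infty$ in the last assertion proves the conjecture. The whole family of inequalities gives a complete description of the fractions that can occur.

\begin{definition}
A pair $(u,m)$ is \emph{attainable} if there are a set $X$ and squares $Q_n$, with sides tending to infinity, such that $U(Q_n)/\vol(Q_n)\to u$ and $M(Q_n)/\vol(Q_n)\to m$.
\end{definition}

\begin{thm}\label{thm:region}
A pair $(u,m)$ is attainable if and only if $u,m\ge0$, $u+m\le1$, and~\eqref{eq:main} holds for all $\om\in(0,\pi/6)$. Moreover, for every attainable pair and every $\om\in[0,\pi/6]$,
\begin{equation}\label{eq:tradeoff}
m\le m_\om\ \Longrightarrow\ u\ge u_\om,\qquad\qquad u\le u_\om\ \Longrightarrow\ m\ge m_\om .
\end{equation}
In particular, $m\ge\eps$ for every covering of the plane.
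\end{thm}

The first implication with $\om=0$ is Thue's theorem. Since the mean value of $N$ is at least $1-u+m$, the second implication yields Kershner's theorem and Fejes T\'oth's bound for partial coverings.

\section{Reduction to a single triangle}\label{sec:reduction}

In this section and the next, $\om\in(0,\pi/6)$ is fixed. We write $\lambda:=\lambda_\om$, $\gamma:=\gamma_\om$, and
\[
\mu:=1+\lambda=\frac{\pi}{6\om},\qquad k:=\sqrt3\tan\om\in(0,1),\qquad \kappa:=1-\gamma=\mu k,\qquad \Gamma:=\frac{\pi\gamma}{2}.
\]
We also need the function
\begin{equation}\label{eq:g}
g(\psi):=\mu\arctan(k\tan\psi)-\kappa\psi,\qquad \psi\in[0,\pi/2).
\end{equation}

\begin{lemma}\label{lem:constants}
We have $0<\gamma<\eps\lambda$. The function $g$ is strictly increasing and strictly convex, and
\[
g(0)=0,\qquad g(\pi/6)=\Gamma/3,\qquad g(\pi/4)>\Gamma .
\]
\end{lemma}
\begin{proof}
Put $t:=6\om/\pi\in(0,1)$, so that $\lambda=(1-t)/t$ and $\gamma=(t-k)/t$. The map $t\mapsto k=\sqrt3\tan(\pi t/6)$ is strictly convex on $[0,1]$. It takes the values $0$ and $1$ at the endpoints and has slope $1+\eps$ at $t=1$. Therefore $1-(1+\eps)(1-t)<k<t$, which is the first assertion.

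The derivative
\[
g'(\psi)=\frac{\kappa}{1-(1-k^2)\sin^2\psi}-\kappa
\]
vanishes at zero and is strictly increasing. Also, $g(\pi/6)=\mu\om-\kappa\pi/6=\gamma\pi/6=\Gamma/3$. Finally, since $\pi/2=3\mu\om$, we have $g(\pi/4)-\Gamma=\mu f(k)$, where
\[
f(s):=\arctan s+\frac{\pi s}{4}-3\arctan\frac{s}{\sqrt3},\qquad f(0)=f(1)=0 .
\]
We compute $(1+s^2)(3+s^2)f'(s)=p(s^2)$ with
\[
p(y):=3+y+\frac{\pi}{4}(1+y)(3+y)-3\sqrt3\,(1+y).
\]
This quadratic satisfies $p(0)=3+3\pi/4-3\sqrt3>0$ and $p(1)=4+2\pi-6\sqrt3<0$, so it changes sign exactly once in $(0,1)$. Hence $f$ first increases and then decreases on $[0,1]$, and $f(k)>0$.
\end{proof}

\subsection{Decomposition along the Voronoi edges}

For $h>0$ and $\psi\in[0,\pi/2)$, let $\Delta(h,\psi)$ be the isosceles triangle with vertices
\begin{equation}\label{eq:position}
a=(-h,0),\qquad b=(h,0),\qquad v=(0,h\tan\psi).
\end{equation}
Its base angles equal $\psi$ and its legs have length $R=h\sec\psi$. Put
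\[
A(h,\psi):=h^2\tan\psi=\vol(\Delta(h,\psi)),\qquad
D(h,\psi):=\vol\big(\Delta(h,\psi)\cap B(a)\cap B(b)\big).
\]
Let $\varphi(h):=\arccos(\min\{h,1\})$. For $h\le1$, this is the base angle at which $R=1$. We define
\begin{equation}\label{eq:F}
F(h,\psi):=\vol\big(\Delta(h,\psi)\setminus(B(a)\cup B(b))\big)+\lambda D\big(h,\min\{\psi,\varphi(h)\}\big)-\gamma A(h,\psi),
\end{equation}
and we extend $F$ to $\psi\in(-\pi/2,\pi/2)$ as an odd function of $\psi$.

If $R\le1$, the two disks cover the triangle, and therefore
\begin{equation}\label{eq:Fsmall}
F(h,\psi)=\lambda D(h,\psi)-\gamma A(h,\psi).
\end{equation}
If $R\ge1$, we use polar coordinates centered at $a$ in the left half of the triangle and at $b$ in the right half. A ray at angle $\theta\ge\varphi(h)$ has length $h\sec\theta\ge1$ and is covered exactly up to distance one. Hence
\begin{equation}\label{eq:Flarge}
F(h,\psi)=F(h,\varphi(h))+\int_{\varphi(h)}^{\psi}(\kappa h^2\sec^2\theta-1)\,d\theta .
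\end{equation}

Let $X$ be periodic. We fix a periodic Delaunay triangulation of $X$, dividing cells with more than three vertices by diagonals. If $e$ is a side of a triangle $T$ and $\alpha$ is the opposite angle of $T$, we set
\[
h_e:=\tfrac12\,\mathrm{length}(e),\qquad \psi_{T,e}:=\pi/2-\alpha .
\]
If $R$ is the circumradius of $T$, then $h_e=R\cos\psi_{T,e}$. The circumcenter is at signed distance $h_e\tan\psi_{T,e}$ from $e$, counted as positive on the side of $T$. We have
\begin{equation}\label{eq:angles}
\sum_{e\subset T}\psi_{T,e}=\frac\pi2,\qquad\text{and}\qquad
\psi_{T,e}+\psi_{T',e}\ge0\quad\text{if $T$ and $T'$ share the side $e$}.
\end{equation}
The inequality is the Delaunay property that the two angles opposite $e$ add up to at most $\pi$. For a function $G(h,\psi)$ that is odd in $\psi$, write
\[
G[T]:=\sum_{e\subset T}G(h_e,\psi_{T,e}).
\]
Sums over edges and triangles of the triangulation are taken modulo the period lattice, whose fundamental domain has area $V$.

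\begin{lemma}\label{lem:decomp}
For every periodic $X$ we have $V(u+\lambda m-\gamma)\ge\sum_T F[T]$.
\end{lemma}
\begin{proof}
Let $e=ab$ be shared by $T$ and $T'$, and put $h=h_e$, $\psi=\psi_{T,e}$, and $\psi'=\psi_{T',e}$. Choose coordinates as in~\eqref{eq:position}, with $T$ in the upper half-plane. The Voronoi edge dual to $e$, which may reduce to a point, consists of the points $(0,h\tan\theta)$ with $-\psi'\le\theta\le\psi$. Let $K_e$ be the union of the two triangles that join this edge to $a$ and to $b$. These triangles lie in the Voronoi cells of $a$ and $b$, respectively, and the sets $K_e$ tile the plane.

Let $W$ be the part of $B(a)\cap B(b)$ lying in $\Delta(h,\varphi(h))$ or in its mirror image in the line $ab$. The function
\[
\rho:=\mathbf 1_{\R^2\setminus(B(a)\cup B(b))}+\lambda\mathbf 1_W-\gamma
\]
is symmetric in that line, and its integral over $\Delta(h,\theta)$ is $F(h,\theta)$ for $\theta\ge0$. The triangles $\Delta(h,\theta)$ are nested. Therefore, whatever the signs of $\psi$ and $\psi'$,
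\[
\int_{K_e}\rho=F(h,\psi)-F(h,-\psi')=F(h,\psi)+F(h,\psi').
\]
Every point of $K_e$ has $a$ or $b$ as a nearest center, so it is uncovered if it lies outside $B(a)\cup B(b)$. Every point of $W$ is multiply covered. Thus $\mathbf 1_{\{N=0\}}+\lambda\mathbf 1_{\{N\ge2\}}-\gamma\ge\rho$ on $K_e$. Summing over $e$ gives the result.
\end{proof}

The terms $F[T]$ need not be nonnegative.

\begin{example}\label{ex:flat}
If all sides of $T$ have length at least two, then~\eqref{eq:Flarge} and~\eqref{eq:angles} give $F[T]=\kappa\vol(T)-\pi/2$. For a nearly flat triangle with sides $2$, $2$, and almost $4$, this is close to $-\pi/2$. Such a triangle has to be paid for by other triangles.
\end{example}

\subsection{Estimates for the doubly covered area}

For $\alpha\in(0,\pi/2]$, let $d(\alpha):=D(\sin\alpha,\pi/2-\alpha)$. This is the doubly covered area of the triangle with legs of length one and apex angle $2\alpha$.

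\begin{lemma}\label{lem:double}
The following statements hold.
\begin{enumerate}
\item[(i)] If $\alpha\ge\pi/4$ and $\psi=\pi/2-\alpha$, then $d(\alpha)=\psi-\sin\psi\cos\psi$.
\item[(ii)] If $\alpha\le\pi/4$, then $d(\alpha)\ge\eps(\alpha+\sin\alpha\cos\alpha)$.
\item[(iii)] If $R\le1$, then $D(R\sin\alpha,\pi/2-\alpha)\ge R^2d(\alpha)$.
\item[(iv)] If $R\le1$, $\alpha<\beta<\pi/2$, and $R\sin\alpha>4/5$, then
\[
D(R\sin\beta,\pi/2-\beta)\le D(R\sin\alpha,\pi/2-\alpha).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The apex $v$ is a vertex of the lens $B(a)\cap B(b)$. The tangents to the lens at $v$ make the angle $\psi$ with the axis of the triangle, and the legs make the angle $\alpha\ge\psi$. Hence the triangle contains the upper half of the lens, whose area is $\psi-\sin\psi\cos\psi$.

(ii) If $\alpha\le\pi/6$, the triangle has diameter one, so $d(\alpha)=\sin\alpha\cos\alpha$. In this range $\alpha\le2\sin\alpha\cos\alpha$, and the claim follows from $3\eps<1$.

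Let $\pi/6\le\alpha\le\pi/4$. The circle $\partial B(b)$ meets the leg $va$ at $v$ and at a point $w$ whose distance from $v$ is $2\cos2\alpha$. The part of the triangle inside $B(b)$ consists of the triangle $bvw$, which has angle $\pi-4\alpha$ at $b$, and a sector of angle $3\alpha-\pi/2$. Its area is therefore $\frac12(\sin4\alpha+3\alpha-\pi/2)$. The same holds for $B(a)$, and the two disks cover the triangle. Hence
\[
d(\alpha)=\sin4\alpha+3\alpha-\frac\pi2-\sin\alpha\cos\alpha,\qquad
d'(\alpha)=8y^2-y-1,\quad y:=\cos2\alpha .
\]
As $y$ decreases from $1/2$ to $0$, the derivative changes sign once, from positive to negative. Thus $d$ is smallest at an endpoint of $[\pi/6,\pi/4]$, and
\[
d(\alpha)\ge\min\Big\{\frac{\sqrt3}{4},\frac\pi4-\frac12\Big\}>0.28>0.21\Big(\frac\pi4+\frac12\Big)\ge\eps(\alpha+\sin\alpha\cos\alpha).
\]

(iii) Dilation by $1/R$ gives the triangle defining $d(\alpha)$, together with disks of radius $1/R\ge1$.

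(iv) Place both triangles as in~\eqref{eq:position}, and let $(x,y)$ be a doubly covered point of the triangle corresponding to $\beta$. We show that it is also a doubly covered point of the triangle corresponding to~$\alpha$. The lens for $\beta$ is contained in the lens for $\alpha$, and $|x|<1-R\sin\beta<1/5$. The triangle with legs $R$ and apex angle $2\theta$ is described by $y\ge0$ and
\[
q(\theta):=\frac{|x|}{\sin\theta}+\frac{y}{\cos\theta}\le R .
\]
Suppose that $q(\alpha)>R$. Since $R>4/5$ and $|x|/\sin\alpha<1/4$, the second term of $q(\alpha)$ exceeds the first, that is, $y\tan\alpha>|x|$. As $\tan\alpha>1$, we get $y\tan^3\theta>|x|$ for all $\theta\in[\alpha,\beta]$, which means that $q'(\theta)>0$. Thus $q(\beta)>R$, a contradiction.
\end{proof}

\subsection{Construction of the potential}

For $h>0$ and $\psi\in[0,\pi/2)$ define
\begin{equation}\label{eq:J}
J(h,\psi):=F(h,\varphi(h))+\gamma\varphi(h)+\kappa\int_0^\psi(h^2\sec^2\theta-1)^+\,d\theta .
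\end{equation}
By~\eqref{eq:Flarge} and $\kappa+\gamma=1$,
\begin{equation}\label{eq:JF}
J(h,\psi)=F(h,\psi)+\gamma\psi\qquad\text{whenever } h\sec\psi\ge1 .
\end{equation}

\begin{lemma}\label{lem:J}
If $h\le1/\sqrt2$, then $J(h,\psi)\ge\Gamma$. If $h>1/\sqrt2$, then $J(h,\psi)\ge g(\psi)$. Moreover, $J(h,\pi/6)=\Gamma/3$ is possible only for $h=\cos\om$.
\end{lemma}
\begin{proof}
Write $\varphi=\varphi(h)$. Suppose first that $h\le1/\sqrt2$, so that $\alpha:=\pi/2-\varphi\le\pi/4$. By~\eqref{eq:Fsmall}, Lemma~\ref{lem:double}(ii), and $\gamma<\eps\lambda$,
\[
J(h,\psi)\ge\lambda d(\alpha)-\gamma\sin\alpha\cos\alpha+\gamma\Big(\frac\pi2-\alpha\Big)\ge\Gamma .
\]

Now let $1/\sqrt2<h\le1$, and put $\bar\psi:=\max\{\psi,\varphi\}$. Lemma~\ref{lem:double}(i) and~\eqref{eq:J} give
\begin{equation}\label{eq:Jexplicit}
J(h,\psi)=\mu(\varphi-\sin\varphi\cos\varphi)+\kappa(\cos^2\varphi\,\tan\bar\psi-\bar\psi).
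\end{equation}
Regard the right-hand side as a function of $\varphi\in[0,\pi/2)$, with $\bar\psi$ fixed. Its derivative is
\[
2\mu\sin\varphi\cos\varphi\,(\tan\varphi-k\tan\bar\psi).
\]
So its only minimizer is $\varphi=\arctan(k\tan\bar\psi)$, where it takes the value $g(\bar\psi)\ge g(\psi)$. For $\psi=\pi/6$, the equality $J(h,\psi)=g(\psi)$ forces $\bar\psi=\pi/6$ and then $\varphi=\om$.

Finally, if $h>1$, then $J(h,\psi)=\kappa(h^2\tan\psi-\psi)\ge J(1,\psi)$, with strict inequality for $\psi>0$.
\end{proof}

We now replace $J$ by a minorant that is monotone in $h$ and is capped at $\Gamma$:
\begin{equation}\label{eq:P}
P(h,\psi):=\min\Big\{\Gamma,\ \inf_{0<h'\le h}J(h',\psi)\Big\}.
\end{equation}
The potential is defined for $\psi\ge0$ by
\begin{equation}\label{eq:Phi}
\Phi(h,\psi):=
\begin{cases}
F(h,\psi) & \text{if } h\sec\psi\le1,\\
P(h,\psi)-\gamma\psi & \text{if } h\sec\psi>1.
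\end{cases}
\end{equation}

\begin{lemma}\label{lem:potential}
The following statements hold.
\begin{enumerate}
\item[(i)] $P$ is nonincreasing in $h$ and nondecreasing in $\psi$.
\item[(ii)] $P(h,\psi)\ge\min\{\Gamma,g(\psi)\}$. In particular, $P(h,\psi)=\Gamma$ for $\psi\ge\pi/4$.
\item[(iii)] $\Phi(h,0)=0$. If $\Phi$ is extended as an odd function of $\psi$, then $S:=F-\Phi$ is nondecreasing in $\psi\in(-\pi/2,\pi/2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (i) follows from~\eqref{eq:J} and~\eqref{eq:P}, and (ii) follows from Lemmas~\ref{lem:constants} and~\ref{lem:J}.

For $h\le1$ we have $\Phi(h,0)=F(h,0)=0$. For $h>1$ we have $0\le P(h,0)\le J(h,0)=0$, so again $\Phi(h,0)=0$. The function $S(h,\cdot)$ vanishes on $[0,\varphi(h)]$. By~\eqref{eq:JF}, it equals $J-P\ge0$ on $(\varphi(h),\pi/2)$. The integrand in~\eqref{eq:J} is nondecreasing in $h$. Hence, for $h'\le h$ and $0\le\psi_1\le\psi_2$,
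\[
J(h',\psi_2)\le J(h',\psi_1)+\big(J(h,\psi_2)-J(h,\psi_1)\big),
\]
and the term in parentheses is nonnegative. Taking the infimum over $h'$ and the minimum with $\Gamma$ gives
\[
P(h,\psi_2)-P(h,\psi_1)\le J(h,\psi_2)-J(h,\psi_1).
\]
Thus $S(h,\cdot)$ is nondecreasing on $[0,\pi/2)$ and vanishes at zero. Its odd extension is therefore nondecreasing.
\end{proof}

Substituting $F=\Phi+S$ in Lemma~\ref{lem:decomp} yields
\begin{equation}\label{eq:reduction}
V(u+\lambda m-\gamma)\ \ge\ \sum_T\Phi[T]+\sum_e\Big(S(h_e,\psi_{T,e})-S(h_e,-\psi_{T',e})\Big),
\end{equation}
where $T$ and $T'$ in the second sum are the triangles sharing $e$. Each term of that sum is nonnegative, by~\eqref{eq:angles} and Lemma~\ref{lem:potential}(iii). It remains to prove that $\Phi[T]\ge0$ for every triangle.

\section{Analysis of the triangles}\label{sec:triangles}

Let $T$ be any nondegenerate triangle, with circumradius $R$ and angles $\alpha_1\le\alpha_2\le\alpha_3$. Put $h_i:=R\sin\alpha_i$ and $\psi_i:=\pi/2-\alpha_i$. Since $h_i\sec\psi_i=R$ for each $i$, the same case of~\eqref{eq:Phi} applies to all three sides. If $T$ is obtuse, then $\psi_3<0$, and
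\begin{equation}\label{eq:obtuse}
\alpha_1<\frac\pi4,\qquad h_3=R\sin(\alpha_1+\alpha_2)>h_2,\qquad |\psi_3|=\frac\pi2-\alpha_1-\alpha_2<\psi_2 .
\end{equation}

\subsection{Triangles with circumradius greater than one}

\begin{lemma}\label{lem:large}
If $R>1$, then $\Phi[T]\ge0$. The inequality is strict if $T$ is neither obtuse nor equilateral.
\end{lemma}
\begin{proof}
If $T$ is not obtuse, then~\eqref{eq:angles} and Lemma~\ref{lem:potential}(ii) give
\[
\Phi[T]=\sum_{i=1}^3P(h_i,\psi_i)-\Gamma\ge\sum_{i=1}^3\min\{\Gamma,g(\psi_i)\}-\Gamma .
\]
At least two of the angles $\psi_i$ are positive. So, if $g(\psi_i)\ge\Gamma$ for some $i$, the right-hand side is positive. Otherwise, Jensen's inequality gives $\sum_i g(\psi_i)\ge3g(\pi/6)=\Gamma$, with equality only if $T$ is equilateral.

If $T$ is obtuse, then
\[
\Phi[T]=\big(P(h_1,\psi_1)-\Gamma\big)+\big(P(h_2,\psi_2)-P(h_3,|\psi_3|)\big).
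\]
By~\eqref{eq:obtuse} we have $\psi_1>\pi/4$, so the first term vanishes by Lemma~\ref{lem:potential}(ii). The second term is nonnegative by~\eqref{eq:obtuse} and Lemma~\ref{lem:potential}(i).
\end{proof}

\subsection{Triangles with circumradius at most one}

\begin{lemma}\label{lem:small}
If $R\le1$, then $\Phi[T]\ge(\eps\lambda-\gamma)\vol(T)>0$.
\end{lemma}
\begin{proof}
Put $D_i:=D(h_i,|\psi_i|)$ and $A_i:=A(h_i,|\psi_i|)$. Then $\vol(T)=A_1+A_2\pm A_3$, with the minus sign when $T$ is obtuse. By~\eqref{eq:Fsmall} and Lemma~\ref{lem:constants}, it suffices to prove that
\begin{equation}\label{eq:goal}
D_1+D_2\pm D_3\ge\eps\vol(T).
\end{equation}

\emph{Case 1: $T$ is not obtuse.} By Lemma~\ref{lem:double}(iii), it suffices to show that
\[
\sum_{i=1}^3 E_i\ge0,\qquad\text{where } E_i:=d(\alpha_i)-\eps\sin\alpha_i\cos\alpha_i .
\]
If $\alpha_i\ge\pi/4$, Lemma~\ref{lem:double}(i) gives $E_i=E(\psi_i)$ with $E(\psi):=\psi-(1+\eps)\sin\psi\cos\psi$. This function is convex on $[0,\pi/4]$ and satisfies $E(\pi/6)=0$ and $E(\psi)\ge-\eps\psi$. If $\alpha_1\ge\pi/4$, the claim follows from Jensen's inequality. If $\alpha_1<\pi/4$, then $\psi_2+\psi_3=\alpha_1<\pi/4$, and hence $E_2+E_3\ge-\eps\alpha_1$. On the other hand, $E_1\ge\eps\alpha_1$ by Lemma~\ref{lem:double}(ii).

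\emph{Case 2: $T$ is obtuse and $h_2>4/5$.} Lemma~\ref{lem:double}(iv), with $\alpha=\alpha_2$ and $\beta=\alpha_1+\alpha_2$, gives $D_3\le D_2$. Furthermore,
\[
A_2-A_3=\frac{R^2}{2}\big(\sin2\alpha_2-\sin2(\alpha_1+\alpha_2)\big)\le R^2\alpha_1 .
\]
Using $\alpha_1<\pi/4$ and parts (ii) and (iii) of Lemma~\ref{lem:double}, we obtain
\[
D_1+D_2-D_3\ge D_1\ge\eps(A_1+R^2\alpha_1)\ge\eps\vol(T).
\]

\emph{Case 3: $T$ is obtuse and $h_2\le4/5$.} Let $T=abc$, with the obtuse angle at $b$, and let $v$ be the circumcenter. The diagonals $ac$ and $vb$ of the convex quadrilateral $vabc$ meet at a point $w$, and $T$ is the union of the triangles $abw$ and $cbw$.

Let $z$ belong to the triangle $avc$. The angle at $v$ between $z$ and $b$ is at most the larger of the angles between $z$ and $a$ and between $z$ and $c$. Hence $\|z-b\|\le\max\{\|z-a\|,\|z-c\|\}$. Consequently, every point counted by $D_3$ lies in all three disks and is also counted by $D_1$ or $D_2$. Therefore
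\begin{equation}\label{eq:twopieces}
D_1+D_2-D_3\ge\vol\big(abw\cap B(a)\cap B(b)\big)+\vol\big(cbw\cap B(c)\cap B(b)\big).
\end{equation}

We claim that the first term is at least $\frac14\vol(abw)$. Let $h\le4/5$ be half the length of $ab$, and let $I$ be the segment concentric with $ab$ and one quarter as long. Each point of $I$ is within distance $5h/4\le1$ of both $a$ and $b$, and so is $v$. Thus the triangle with base $I$ and apex $v$ lies in the closure of $B(a)\cap B(b)$. Parameterize the triangle $avb$ by
\[
(s,t)\mapsto v+t\big((1-s)a+sb-v\big),\qquad (s,t)\in[0,1]^2 .
\]
The area element is a constant multiple of $t\,dt\,ds$. The triangle $abw$ is given by $t\ge1/(1+\sigma s)$ for some $\sigma>0$. So its area is distributed over $s\in[0,1]$ with density proportional to $1-(1+\sigma s)^{-2}$, which is concave. The mean of a concave function over $[3/8,5/8]$ is at least its mean over $[0,1]$, and the claim follows.

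The same argument applies to $cbw$. Hence the right-hand side of~\eqref{eq:twopieces} is at least $\frac14\vol(T)$, and $\frac14>\eps$. This proves~\eqref{eq:goal}.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
Inequality~\eqref{eq:main} follows from~\eqref{eq:reduction} and Lemmas~\ref{lem:large} and~\ref{lem:small}. We saw in Section~\ref{sec:problem} that $X_\om$ gives equality.

Conversely, suppose that equality holds. Then every term on the right-hand side of~\eqref{eq:reduction} vanishes. By the same two lemmas, every triangle has circumradius greater than one and is either obtuse or equilateral.

Suppose that obtuse triangles occur. Choose a side $e$ of an obtuse triangle $T$ so that $e$ is as short as possible among all such sides. Put $h=h_e$ and $\psi=\psi_{T,e}$, so that $\psi>\pi/4$ and $\psi>\varphi(h)$. Let $T'$ be the other triangle containing $e$, and put $\psi'=\psi_{T',e}$. If $\psi'=-\psi$, then $T'$ is obtuse and $e$ is its longest side, contrary to the choice of $e$. Hence $-\psi'<\psi$. For $\theta>\max\{\pi/4,\varphi(h)\}$ we have $S(h,\theta)=J(h,\theta)-\Gamma$, which is strictly increasing in $\theta$. So the term of~\eqref{eq:reduction} corresponding to $e$ is positive, a contradiction.

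Thus all triangles are equilateral, and $X$ is a hexagonal lattice with some minimal distance $2h$. Equality in~\eqref{eq:reduction}, with all terms zero, gives $\Phi[T]=0$ and $S(h,\pi/6)=0$, and hence $F(h,\pi/6)=0$. By~\eqref{eq:JF}, $J(h,\pi/6)=\Gamma/3$. Lemma~\ref{lem:J} now gives $h=\cos\om$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume that $Q=[0,L]^2$ and discard all centers outside $(-1,L+1)^2$. If no center remains, then $U(Q)=L^2$ and~\eqref{eq:finite} holds because $\gamma_\om<1$.

Suppose next that $X$ is finite and nonempty. The periodic set $X+(L+2)\mathbb Z^2$ has the same multiplicity function as $X$ on $Q$. Apply Theorem~\ref{thm:periodic} on the fundamental domain $[-1,L+1]^2$. The part of this domain outside $Q$ has area $4L+4$, so it contributes at most $\max\{1,\lambda_\om\}(4L+4)$ to $U+\lambda_\om M$. This gives~\eqref{eq:finite}.

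If $X$ is infinite, choose finite sets $X_1\subset X_2\subset\cdots\subset X$ whose disks together have the same union as those of $X$. This is possible because the disks are open. The uncovered areas of $X_n$ in $Q$ converge to $U(Q)$, and their multiply covered areas are at most $M(Q)$. So~\eqref{eq:finite} passes to the limit.

Finally, for $\om=\pi/12$, inequality~\eqref{eq:finite} reads $L^2-U(Q)-M(Q)\le(\sqrt{48}-6)(L+2)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:region}]
The conditions are necessary by Theorem~\ref{thm:general}. Suppose now that $(u,m)$ satisfies them. Since $\gamma_\om=u_\om+\lambda_\om m_\om$, we have
\[
(u-u_\om)+\lambda_\om(m-m_\om)\ge0,
\]
which proves~\eqref{eq:tradeoff} for $\om\in(0,\pi/6)$. The remaining nontrivial cases are $m=0$ with $\om=0$, and $u=0$ with $\om=\pi/6$. They follow by letting $\om$ tend to the respective endpoint.

To prove sufficiency, we first show that $(u,m)$ is a convex combination of $(1,0)$, $(0,1)$, and some $(u_\om,m_\om)$. If $u\ge u_0$, take $\om=0$. Otherwise, choose $\om$ with $u_\om=u$; then $m_\om\le m\le1-u$ by~\eqref{eq:tradeoff}, and the claim follows. These three pairs are realized by the empty set, by the union of two disjoint translates of $X_{\pi/6}$, and by $X_\om$, respectively. Take squares $Q_n$ that are far apart and have sides tending to infinity. Cut each of them into three strips in the proportions of the convex combination, and use one of the three arrangements in each strip. The strip boundaries affect an area of the order of the side of $Q_n$, so $(u,m)$ is attained.
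\end{proof}

\section{Final considerations}\label{sec:final}

The trade-off between uncovered and multiply covered area is now known for all arrangements of identical disks in the plane, and the optimal periodic arrangement is unique for every positive weight. The bounds also apply to random arrangements. If the law of $X$ is invariant under translations, taking expectations in Theorem~\ref{thm:general} and letting $L\to\infty$ shows that a given point lies in exactly one disk with probability at most $\sqrt{48}-6$.

Several extensions are left open. The decomposition of Lemma~\ref{lem:decomp} has a natural analog for spherical caps and for translates of a centrally symmetric convex disk. However, Lemma~\ref{lem:double}(ii) and the inequality $g(\pi/4)>\Gamma$ are specific to Euclidean circles and would have to be replaced. In three dimensions, the densest lattice packing and the thinnest lattice covering use different lattices, so no single family of similar lattices is optimal throughout. The present argument says nothing about the three-dimensional question raised in~\cite{eik}.

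\end{document}
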